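\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\H}{{\mathbb H}}
\newcommand{\Sg}{{\mathcal S}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Weakly quasiregular maps of Heisenberg and Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a Carnot group of homogeneous dimension $\nu$. We prove that a weakly $K$-quasiregular map of $G$ is quasiregular if it lies in $W^{1,p}$ with $p\ge\nu-c/K$. For maps of the Heisenberg group that preserve the coorientation of the contact planes, we show that Liouville's theorem holds in $W^{1,1}$. The critical exponent for these maps equals $\nu/2$ for $K=1$, tends to $\nu/2$ as $K\to1$, and tends to $\nu$ as $K\to\infty$.
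\end{abstract}

\maketitle

\section{Introduction}

The distortion inequality that defines quasiregular maps makes sense for any Sobolev map, but the usual theory applies only when the Jacobian is integrable. It is therefore natural to ask how much integrability has to be assumed. Let $G$ be a Carnot group of homogeneous dimension $\nu\ge2$, let $U\subset G$ be open, and let $K\ge1$. A map $f\in W^{1,1}_\loc(U,G)$ is {\it weakly $K$-quasiregular} if
$$|D_hf|^\nu\le K\det D_Pf\quad\text{almost everywhere.}$$
Here $D_Pf$ is the Pansu differential and $|D_hf|$ is the operator norm of its horizontal part. Such a map is {\it quasiregular} if it also belongs to $W^{1,\nu}_\loc$.

For $G=\R^\nu$, Iwaniec~\cite{I} proved that weakly $K$-quasiregular maps in $W^{1,p}_\loc$ are quasiregular if $p<\nu$ is close to $\nu$, depending on $K$. Faraco and Zhong~\cite{FZ} later found a short proof. Iwaniec and Martin~\cite{IM} showed that in even dimensions $\nu\ge4$ Liouville's theorem on conformal maps holds in $W^{1,\nu/2}_\loc$ and fails below this exponent. For maps of small distortion see also~\cite{MSY}.

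In Carnot groups, quasiregular maps were introduced by Heinonen and Holopainen~\cite{HH} and studied further in \cite{D}, \cite{V}, \cite{KMX}. Liouville's theorem in the Heisenberg group $\H^n$ was proved by Kor\'anyi and Reimann~\cite{KR} for $C^4$ maps, by Capogna~\cite{C} for $1$-quasiconformal maps, and by Dairbekov~\cite{D} for $1$-quasiregular maps. These results assume at least $W^{1,\nu}_\loc$. The related theorems on CR maps of Alexander~\cite{A} and of Pinchuk and Tsyganov~\cite{PT} assume at least continuity. Kleiner, M\"uller and Xie \cite[Question~1.7]{KMX} asked for which $p<\nu$ a weakly quasiregular map in $W^{1,p}$ must lie in $W^{1,\nu}$.

\medskip
In this paper we answer their question up to the exact value of the threshold, and we find the exact value in the conformal case in Heisenberg groups. Our first result holds in all Carnot groups.

\begin{theorem}\label{carnot}
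For every Carnot group $G$ there is $c>0$ such that every weakly $K$-quasiregular map in $W^{1,p}_\loc(U,G)$ with $p\ge\nu-c/K$ is quasiregular.
\end{theorem}

In $\H^n=\C^n\times\R$ we have $\nu=2n+2$. The Pansu differential has the form $(z,t)\mapsto(Az,\lambda t)$, and its determinant is $\lambda^{n+1}$. Thus the Jacobian detects the sign of $\lambda$ only for even $n$; see~\cite{BLP} for this observation and its topological consequences. We call $f$ {\it positive} if $\lambda\ge0$ almost everywhere. For even $n$, every weakly quasiregular map is positive. The {\it conjugate} of $f$ is its composition with $(z,t)\mapsto(\bar z,-t)$. A {\it M\"obius map} is an element of $PU(n+1,1)$ acting on $\H^n\cup\{\infty\}$.

\begin{theorem}\label{liouville}
Let $U\subset\H^n$ be a domain, and let $f\in W^{1,1}_\loc(U,\H^n)$ be weakly $1$-quasiregular.
\begin{itemize}
\item[(a)] If $f$ is positive, then it agrees almost everywhere with a constant or with a M\"obius map.
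\item[(b)] If $n\ge3$ and $f\in W^{1,n}_\loc$, then $f$ or its conjugate is positive.
\end{itemize}
\end{theorem}

So for positive maps, in contrast with the Euclidean case, lowering the exponent produces no new weakly conformal maps. Let $p_n(K)$ be the infimum of all $p$ such that every positive weakly $K$-quasiregular map of class $W^{1,p}_\loc$ on an open subset of $\H^n$ is quasiregular.

\begin{theorem}\label{critical}
For all $n\ge1$ we have $p_n(K)<2n+2$ and
$$p_n(1)=n+1,\qquad\lim_{K\to1}p_n(K)=n+1,\qquad\lim_{K\to\infty}p_n(K)=2n+2.$$
The infimum is attained for $K=1$. If $n\ge2$, then every weakly $1$-quasiregular map in $W^{1,n+1}_\loc$, positive or not, is smooth.
\end{theorem}

The proof of Theorem~\ref{carnot} follows the scheme of \cite{FZ}, with the pullback theorem of \cite{KMX} in place of the Piola identity. It uses Lipschitz truncation as in Lewis~\cite{L}, a method applied to subelliptic equations in~\cite{ZG}. It is confined to $p\ge\nu-1$, so Theorem~\ref{liouville} needs a different idea. We extend $f$ holomorphically and rescale the extension at points of Pansu differentiability, in the manner of Pinchuk's scaling method~\cite{Pi}. A scale invariant determinant, which measures how the extension bends complex hyperplanes, then has boundary value zero on a set of positive measure. By Privalov's theorem it vanishes identically. Theorem~\ref{liouville} in turn implies that suitable mollifications of a map of small distortion have almost nonnegative Jacobian, and this leads to Theorem~\ref{critical}.

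\medskip
Section 2 contains background and a criterion for quasiregularity. Theorems \ref{carnot} and \ref{liouville} are proved in Sections 3 and 4. Section 5 treats maps of small distortion, and Section 6 gives the examples that complete the proof of Theorem~\ref{critical}.

\section{Sobolev maps and a criterion for quasiregularity}

We equip $G$ with a Carnot--Carath\'eodory metric $d$, the dilations $\delta_r$ and a left invariant volume form $\vol$. The identity is $e$, the horizontal gradient is $\nabla_h$, and $aB$ is the ball with the center of $B$ and $a$ times its radius. By $M$ we denote the uncentered maximal operator. Unless stated otherwise, constants $C$ depend only on $G$.

A measurable map $f\colon U\to G$ lies in $W^{1,p}_\loc(U,G)$ if there is $g\in L^p_\loc(U)$ such that $\psi\circ f\in W^{1,p}_\loc(U)$ and $|\nabla_h(\psi\circ f)|\le g$ for every $1$-Lipschitz function $\psi$ on $G$. We use the following facts for $1\le p<\nu$; see \cite[Section~2 and the appendices]{KMX} and~\cite{HK}.
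\begin{itemize}
\item[(S1)] For almost every $x$, the maps $y\mapsto\delta_{1/r}(f(x)^{-1}f(x\delta_ry))$ converge in $L^p_\loc$, as $r\to0$, to a graded homomorphism $D_Pf(x)$. One may take $g=|D_hf|$, and the chain rule holds for smooth Lipschitz $\psi$. In particular, $f\in W^{1,p'}_\loc$ whenever $|D_hf|\in L^{p'}_\loc$.
\item[(S2)] On a ball $B$ of radius $r$,
$$\inf_{c\in G}\fint_Bd(f,c)^p\le Cr^p\fint_B|D_hf|^p.$$
A real valued Sobolev function $v$ satisfies
$$\inf_{a\in\R}\Bigl(\fint_B|v-a|^\nu\Bigr)^{1/\nu}\le Cr\Bigl(\fint_B|\nabla_hv|^{\nu/2}\Bigr)^{2/\nu}.$$
\item[(S3)] If $p>1$ and $\int_B(d(f_j,e)^p+|D_hf_j|^p)$ is bounded, then a subsequence converges in $L^p$ to a map $f\in W^{1,p}(B,G)$, and $D_hf_j\rightharpoonup D_hf$ in $L^p$.
\end{itemize}

Fix a horizontal unit vector $X_1$, and let $x_1\colon G\to\R$ be the corresponding horizontal coordinate. The form $\omega=\iota_{X_1}\vol$ is closed and left invariant. It satisfies $dx_1\wedge\omega=\vol$ and $\delta_r^*\omega=r^{\nu-1}\omega$. For a Sobolev map $f$ we write throughout
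$$D=|D_hf|,\qquad J=\det D_Pf,\qquad u=x_1\circ f.$$

\begin{lemma}\label{criterion}
There is $\theta_0=\theta_0(G)>0$ with the following property. Let $\nu/2<p_0<\nu$, $f\in W^{1,p_0}_\loc(U,G)$ and $\Lambda>0$. Suppose that
\begin{equation}\label{local}
\int_BD^p\le\theta_0\int_{10B}D^p+\Lambda r^{-p}\int_{10B}|u-a|^p
\end{equation}
for all $a\in\R$, all balls $B$ of radius $r$ with $10B\Subset U$, and all $p\in[p_0,\nu)$ for which $f\in W^{1,p}_\loc$. Then $f\in W^{1,\nu}_\loc$.
\end{lemma}

\begin{proof}
Let $p$ be such an exponent, let $2B\Subset U$, and put $\rho=\dist(\cdot,G\setminus2B)$. Cover $2B$ by Whitney balls $B_j=B(y_j,r_j)$, $r_j=\rho(y_j)/20$, such that the balls $10B_j$ have bounded overlap. We multiply \eqref{local} for $B_j$ by $r_j^p$ and sum, which gives
$$\int_{2B}(\rho D)^p\le C\theta_0\int_{2B}(\rho D)^p+C\Lambda\int_{2B}|u-a|^p.$$
Choose $\theta_0$ so that $C\theta_0\le1/2$. The first term on the right can then be absorbed, and (S2) yields
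\begin{equation}\label{reverse}
\Bigl(\fint_BD^p\Bigr)^{1/p}\le C(G,\Lambda)\Bigl(\fint_{2B}D^{\nu/2}\Bigr)^{2/\nu}.
\end{equation}
Let $p^*$ be the supremum of all $p\le\nu$ with $D\in L^p_\loc$. The right side of \eqref{reverse} does not depend on $p$, so $D\in L^{p^*}_\loc$ by Fatou's lemma. If $p^*<\nu$, then \eqref{reverse} holds for $p=p^*$. By Gehring's lemma \cite[Theorem~3.22]{BB}, such a reverse H\"older inequality implies $D\in L^p_\loc$ for some $p>p^*$. This contradiction shows that $p^*=\nu$.
\end{proof}

\section{Truncation of the Jacobian in Carnot groups}

Let $V=\operatorname{adj}(D_Pf)X_1$, so that the Pansu pullback of $\omega$ is $f_P^*\omega=\iota_V\vol$. Since $D_Pf$ is graded, $V$ is a horizontal vector field, and
$$|V|\le CD^{\nu-1},\qquad Vu=J.$$

\begin{lemma}\label{piola}
If $f\in W^{1,\nu-1}_\loc(U,G)$, then $\int Vv=0$ for every Lipschitz function $v$ with compact support in $U$.
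\end{lemma}

\begin{proof}
Say that a left invariant form $\alpha$ has weight $w_\alpha$ if $\delta_r^*\alpha=r^{w_\alpha}\alpha$. By \cite[Theorem~1.3]{KMX}, a map $f\in W^{1,p}_\loc$ has smooth mollifications $f_\rho$ with $f_\rho^*\alpha\wedge\eta\to f_P^*\alpha\wedge\eta$ in $L^1_\loc$, provided that $\alpha,\eta$ have complementary degrees, $w_\alpha+w_\eta\ge\nu$, and $p$ is at least $w_\alpha$ and at least the step of $G$.

The step is at most $\nu-1$. So the theorem applies to $\alpha=\omega$ and to each member $\eta$ of a graded basis of left invariant $1$-forms. For smooth $v$ we have $\int f_\rho^*\omega\wedge dv=0$, and in the limit $\int Vv=0$. The general case follows by mollifying $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{carnot}]
Let $f\in W^{1,p}_\loc$ be weakly $K$-quasiregular, where $p=\nu-\epsilon$ and $0<\epsilon\le1/2$. We shall verify \eqref{local}. Take a cutoff function $1_B\le\phi\le1_{2B}$ with $|\nabla_h\phi|\le1/r$, and put
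$$v=\phi\,(u-a),\qquad b=|u-a|/r,\qquad g=(D+b)1_{2B},\qquad m=Mg.$$
Then $|\nabla_hv|\le g$. Outside $3B$ we have $m\le t_0:=C\fint_{2B}g$, and we may assume that $t_0>0$.

Let $t>t_0$. Off a null set, $v$ is $Ct$-Lipschitz on $\{m\le t\}$ by \cite[Theorem~3.2]{HK}. McShane's theorem extends this restriction to a $Ct$-Lipschitz function on $G$, which vanishes outside $\overline{3B}$. Applying Lemma~\ref{piola} to the extension, we get
$$\int_{\{m\le t\}}Vv\le Ct\int_{\{m>t\}}D^{\nu-1}.$$
We multiply by $\epsilon t^{-1-\epsilon}$ and integrate over $t>t_0$. With $\mu=\max(m,t_0)$ the result is
$$\int(Vv)\,\mu^{-\epsilon}\le C\epsilon\int_{3B}D^{\nu-1}\mu^{1-\epsilon}\le C\epsilon\int_{3B}(D^p+\mu^p).$$
Fubini's theorem applies because $|Vv|\mu^{-\epsilon}\le Cg^p$.

Now $Vv=\phi J+(u-a)V\phi$, where $J\ge D^\nu/K$, and $\mu\ge D$ almost everywhere on $2B$. Since $p\ge3/2$, the maximal theorem gives $\int_{3B}\mu^p\le C\int g^p$. Finally, $D^p\le D^\nu\mu^{-\epsilon}+\epsilon\mu^p$ by the weighted inequality of arithmetic and geometric means. Together these facts imply
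$$\int_BD^p\le C_1K\int_{3B}\bigl(bD^{p-1}+\epsilon D^p+\epsilon b^p\bigr)$$
with $C_1=C_1(G)$. Put $c=\min\{1/2,\theta_0/(2C_1)\}$. If $\epsilon\le c/K$, then Young's inequality for $bD^{p-1}$ gives \eqref{local} with $\Lambda=\Lambda(G,K)$. The theorem follows from Lemma~\ref{criterion} with $p_0=\nu-c/K$.
\end{proof}

\section{Weakly conformal maps of the Heisenberg group}

We use the group law $(z,t)(z',t')=(z+z',t+t'+2\im z\cdot\bar z')$ and the left invariant fields $Z_j=\partial_{z_j}+i\bar z_j\partial_t$ and $T=\partial_t$. The contact form is $\theta=dt+2\sum(x_jdy_j-y_jdx_j)$. A distribution $v$ is {\it CR} if $\bar Z_jv=0$ for all $j$.

If $(z,t)\mapsto(Az,\lambda t)$ is a homomorphism, then the real linear map $A$ multiplies the symplectic form by $\lambda$. The inequality $|A|^\nu\le\lambda^{n+1}$ therefore forces all singular values of $A$ to equal $|\lambda|^{1/2}$. In that case $A$ is complex linear if $\lambda\ge0$, and antilinear if $\lambda\le0$. Conversely, if $A$ is complex linear, then $A^*A=\lambda I$. So a Sobolev map is positive and weakly $1$-quasiregular exactly when $D_hf$ is complex linear almost everywhere.

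We identify $\H^n$ with the boundary of the Siegel domain
$$\Sg=\{(z,w)\in\C^n\times\C:\ \im w>|z|^2\}.$$
For $x=(z,t)\in\H^n$ and $s\ge0$ we write $(x,s)$ for the point with $w=t+i|z|^2+is$. Left translation by $(z_0,t_0)$ and dilation by $r$ extend to the complex affine maps
\begin{equation}\label{affine}
(z,w)\mapsto(z+z_0,\ w+t_0+i|z_0|^2+2iz\cdot\bar z_0),\qquad(z,w)\mapsto(rz,r^2w).
\end{equation}
Their determinants are $1$ and $r^{n+2}$.

The M\"obius maps are the projective transformations that preserve $\Sg$. Those that fix $\infty$ are the similarities of $\H^n$. Any other M\"obius map $\gamma$ is the inversion $(z,w)\mapsto(iz/w,-1/w)$ composed on both sides with similarities. It has a {\it pole} $x_\infty\in\H^n$, and
\begin{equation}\label{pole}
C^{-1}a\,d(x,x_\infty)^{-2}\le|D_h\gamma(x)|\le Ca\,d(x,x_\infty)^{-2}
\end{equation}
for some $a>0$. In particular, $|D_h\gamma|^{n+1}$ is not integrable near the pole.

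\medskip
We begin with a local formula for holomorphic extensions. Let $\chi\ge0$ be a smooth function on $\C$ of integral one, radial about $i$ and supported in $\{|w-i|<1/2\}$. Let $k(z,t)$ be the multiple of $\chi(t+i|z|^2)|z|^{2-2n}$ with integral one. Then $k\in C_c^\infty(\H^n)$. For a distribution $v$ put
$$\E v(x,s)=\int v(x\,\delta_{\sqrt s}\,y)\,k(y)\,dy.$$
Let $\Delta=\{(z,w)\in\overline\Sg:|w-i|\le1/2\}$. If $\Phi$ is continuous on $x\delta_{\sqrt s}\Delta$ and holomorphic in its interior, then
\begin{equation}\label{mean}
\Phi(x,s)=\E(\Phi|_{\H^n})(x,s).
\end{equation}
Indeed, by \eqref{affine} it suffices to consider $(x,s)=(e,1)$. There we apply the mean value property first on the spheres $|z|^2=\im w$ and then in the variable $w$.

By a {\it box} we mean a set $Q=\{|z-z_0|<\epsilon,\ |t-t_0|<\epsilon\}\subset\H^n$. We write $Q^+=Q\times(0,\epsilon)\subset\Sg$.

\begin{lemma}\label{extension}
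Every point of an open set $U\subset\H^n$ is the center of a box $Q\Subset U$ such that $\E v$ is defined and holomorphic on $Q^+$ for all CR distributions $v$ on $U$.
\end{lemma}

\begin{proof}
Fix a ball $U'\Subset U$ around the point. By Lewy's theorem \cite[Theorem~2.6.13]{Ho}, all smooth CR functions on $U'$ extend holomorphically to one fixed one-sided neighborhood of the point, and the extensions are continuous up to the boundary. If $Q$ is small, then \eqref{mean} shows that the extension of $v$ equals $\E v$ on $Q^+$. A CR distribution is the limit of its mollifications $v^\epsilon$ by left translations, and these are smooth CR functions. Then $\E v^\epsilon\to\E v$ locally uniformly.
\end{proof}

\begin{lemma}\label{unique}
Let $P=\sum_\alpha\bar z^\alpha P_\alpha(z,w)$ be a finite sum with coefficients holomorphic on $Q^+$. Suppose that for all $(z,t)$ in a subset of $Q$ of positive measure, and for all $a>0$,
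$$P((z,t'),s)\to0\quad\text{as } s\to0,\ |t'-t|\le as.$$
Then all $P_\alpha$ vanish identically.
\end{lemma}

\begin{proof}
For fixed $z$, the function $P$ is holomorphic in $w$ on a rectangle. By Fubini's theorem, for $z$ in a set of positive measure it has nontangential limit zero on a set of positive length. By Privalov's uniqueness theorem \cite[Chapter~III]{Ko} it vanishes for these $z$. Since $P$ is real analytic, $P=0$ on $Q^+$. Applying $\partial_{\bar z}^\alpha$ in order of decreasing degree gives $P_\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{liouville}(a)]
Let $Q$ be a box as in Lemma~\ref{extension}. We show that $f$ is constant or M\"obius on $Q$. This suffices, since $U$ is connected and two such maps that agree on an open set coincide. We may assume that $D_hf\ne0$ on a subset of $Q$ of positive measure.

The first step is to extend $f$. The Cayley transform $\psi(z,w)=(2z,w-i)/(w+i)$ maps $\Sg$ biholomorphically onto the unit ball of $\C^{n+1}$. On $\H^n$ it is a smooth Lipschitz CR map into the unit sphere. By (S1), $\psi\circ f$ is CR. Hence $\Phi=\E(\psi\circ f)$ is holomorphic on $Q^+$. It satisfies $|\Phi|\le1$, and $\Phi(\cdot,s)\to\psi\circ f$ in $L^1(Q)$ as $s\to0$. As $\Phi$ is not constant, we have $|\Phi|<1$. So
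$$\Psi=\psi^{-1}\circ\Phi\colon Q^+\to\Sg$$
is holomorphic.

The second step is to rescale $\Psi$. Let $x=(z,t)\in Q$ be a point where (S1) holds and $D_hf(x)\neq0$. The differential extends to the invertible complex linear map $L(z',w')=(Az',\lambda w')$. Put
$$\sigma_r=x\,\delta_r,\qquad\gamma_r=\delta_{1/r}\circ f(x)^{-1},\qquad\Psi_r=\gamma_r\circ\Psi\circ\sigma_r,\qquad f_r=\gamma_r\circ f\circ\sigma_r,$$
where the translations act as in \eqref{affine}. The map $\psi\gamma_r\psi^{-1}$ extends continuously to the closed ball. Therefore $\psi\circ\Psi_r$ is a bounded holomorphic map whose boundary values, in the sense of convergence in measure, are $\psi\circ f_r$. We apply \eqref{mean} to its translates by $w\mapsto w+i\epsilon$ and let $\epsilon\to0$. This shows that $\psi\circ\Psi_r=\E(\psi\circ f_r)$ on any given compact subset of $\Sg$, once $r$ is small. Since $f_r\to L$ locally in measure and $\E(\psi\circ L)=\psi\circ L$, we conclude that
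\begin{equation}\label{blowup}
\Psi_r\to L\quad\text{locally uniformly on }\Sg.
\end{equation}
The derivatives converge as well. In particular, $\det\Psi'$ does not vanish identically.

The third step concerns the second derivative of $\Psi$. For $\zeta\in\C^n$ let $\xi_j=(e_j,2i\zeta_j)\in\C^{n+1}$, and define
$$P_{jl}(\,\cdot\,;\zeta)=\det\bigl(\Psi'\xi_1,\dots,\Psi'\xi_n,\Psi''(\xi_j,\xi_l)\bigr),\qquad1\le j,l\le n.$$
This is a polynomial in $\zeta$ with holomorphic coefficients on $Q^+$. For $\zeta=\bar z$, the linear part of $\sigma_r$ sends $(e_j,0)$ to $r\xi_j$. The determinant contains $n+2$ such vectors, while $\det\gamma_r'=r^{-(n+2)}$. Thus for $a\in\R$,
$$P_{jl}\bigl(((z,t+r^2a),r^2);\bar z\bigr)=\det\bigl(\partial_1\Psi_r,\dots,\partial_n\Psi_r,\partial_j\partial_l\Psi_r\bigr)(0,a+i).$$
By \eqref{blowup} and the linearity of $L$, the right side tends to zero as $r\to0$, uniformly for bounded $a$. This holds for all $x$ in a set of positive measure. By Lemma~\ref{unique}, $P_{jl}=0$ for all $\zeta$.

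The last step is classical. We work near a point where $\Psi'$ is invertible, and put $\Gamma=(\Psi')^{-1}\Psi''$. We have shown that $\Gamma(H,H)\subset H$ for every hyperplane $H$ spanned by vectors $\xi_1,\dots,\xi_n$. By continuity this holds for all complex hyperplanes. Hence $\Gamma(\xi,\xi)\in\C\xi$ for all $\xi$, and so $\Gamma(\xi,\xi)=2\ell(\xi)\xi$ for a holomorphic $1$-form $\ell$. With indices now running from $1$ to $n+1$, this reads
$$\partial_j\partial_l\Psi=\ell_j\,\partial_l\Psi+\ell_l\,\partial_j\Psi.$$
Let $s_{jl}=\partial_l\ell_j-\ell_j\ell_l$. For $j\ne l$, the identity $\partial_l(\partial_j\partial_j\Psi)=\partial_j(\partial_j\partial_l\Psi)$ becomes
$$2s_{jl}\,\partial_j\Psi=s_{jj}\,\partial_l\Psi+s_{lj}\,\partial_j\Psi.$$
Since $n+1\ge2$, it follows that all $s_{jl}$ vanish. Then $\ell$ is closed, and if we write $\ell=-dq/q$, both $q$ and $q\Psi$ have vanishing second derivatives.

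Thus $\Psi$ is the restriction to $Q^+$ of an invertible projective transformation, which agrees with $f$ almost everywhere on $Q$. This transformation takes an open piece of the quadric $\partial\Sg$ into $\partial\Sg$. So it preserves the defining Hermitian form up to a factor, and the factor is positive because $\Psi(Q^+)\subset\Sg$. It is therefore a M\"obius map.
\end{proof}

The proof of part (b) uses the computation behind the middle differential of Rumin's complex~\cite{R}.

\begin{proof}[Proof of Theorem~\ref{liouville}(b)]
Let $F\colon U\to\C^n$ be the horizontal part of $f$, and let $\Omega=dz_1\wedge\dots\wedge dz_n$. Write $d_h$ for the horizontal part of the exterior derivative. Since $D_hf$ is linear or antilinear at almost every point,
$$\alpha:=d_hF_1\wedge\dots\wedge d_hF_n=h\,\Omega+h'\,\overline\Omega$$
with $h,h'\in L^1_\loc$. Moreover, $h\ne0$ exactly where $\lambda>0$.

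Let $F^\epsilon$ be a mollification of $F$, and write $dF_1^\epsilon\wedge\dots\wedge dF_n^\epsilon=\alpha^\epsilon+\theta\wedge\beta^\epsilon$ with horizontal forms $\alpha^\epsilon,\beta^\epsilon$. This form is closed, which means that
$$d\theta\wedge\beta^\epsilon=-d_h\alpha^\epsilon,\qquad T\alpha^\epsilon=d_h\beta^\epsilon.$$
As $f\in W^{1,n}_\loc$, we have $\alpha^\epsilon\to\alpha$ in $L^1_\loc$. The wedge product with $d\theta$ is an isomorphism from horizontal $(n-1)$-forms to horizontal $(n+1)$-forms. Hence $\beta^\epsilon$ converges in distributions to a form $\beta$, and both equations pass to the limit. The first one gives
$$\beta=c_n\sum_j(\bar Z_jh)\,\iota_{Z_j}\Omega+\beta',$$
where $c_n\ne0$ and $\beta'$ has type $(0,n-1)$. For $n\ge3$, neither $T\alpha$ nor $d_h\beta'$ has a component of type $(n-1,1)$. That component of the second equation therefore says
$$\bar Z_l\bar Z_jh=0\quad\text{for all }j,l.$$
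So $h_j=\bar Z_jh$ and $h_0=h-\sum_j\bar z_jh_j$ are CR distributions.

Let $Q$ be a box as in Lemma~\ref{extension}, and put $P=\E h_0+\sum_j\bar z_j\,\E h_j$ on $Q^+$. Integration by parts gives
$$P(x,s)=\int h(x\,\delta_{\sqrt s}\,y)\,k'(y)\,dy,\qquad k'=k+\sum_j\bar Z_j(\bar z_jk).$$
The kernel $k'$ is smooth and compactly supported, with integral one. Consequently, at every Lebesgue point $x$ of $h$, the limit of $P$ in the sense of Lemma~\ref{unique} is $h(x)$. If $h$ vanishes on a subset of $Q$ of positive measure, then $P=0$, and so $h=0$ almost everywhere on $Q$. Since $U$ is connected, either $h=0$ almost everywhere or $h\ne0$ almost everywhere. In the first case the conjugate of $f$ is positive, and in the second case $f$ is positive.
\end{proof}

\section{Maps of small distortion}

In this section $G=\H^n$ and $q=n+1$. We regard $\H^n$ as $\R^{2n+1}$, so that left translations and dilations are affine maps. For a map $g$ we put $\|g\|=\int_{B(e,2)}|g|$, with the Euclidean norm under the integral. Since $q\ge2$, bounds or convergence in $L^q$ for the metric $d$ imply the same for $\|\cdot\|$. Let $\mathcal L(a)$ be the set of maps $(z,t)\mapsto(Az,\lambda t)$ with $A$ complex linear, $A^*A=\lambda I$ and $0\le\lambda\le a^2$.

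\begin{lemma}\label{flat}
There is $C_0=C_0(n)$ such that for every $\eta>0$ there are $R\ge2$ and $K_0\in(1,2]$ with the following property. If $g\in W^{1,q}(B(e,R),\H^n)$ is positive and weakly $K_0$-quasiregular, and $\fint_{B(e,R)}|D_hg|^q\le1$, then $\|c^{-1}g-L\|<\eta$ for some $c\in\H^n$ and $L\in\mathcal L(C_0)$.
\end{lemma}

\begin{proof}
Suppose that $\gamma$ is constant or M\"obius and that $\fint_{B(e,R)}|D_h\gamma|^q\le1$. By \eqref{pole}, $\gamma$ has no pole in $B(e,R)$, and $|D_h\gamma|\le C_0$ on $B(e,R/2)$ with $C_0=C_0(n)$. Assume that the lemma fails for this $C_0$ and some $\eta$.

Fix $R$, and take counterexamples $g_j$ with distortions $K_j\to1$. By (S2) and (S3), after left translations and passage to a subsequence, they converge to a map $\gamma_R$ that satisfies the same integral bound. The antilinear part of $D_hg_j$ is at most $o(1)|D_hg_j|$, so $D_h\gamma_R$ is complex linear. By Theorem~\ref{liouville}(a), $\gamma_R$ is constant or M\"obius. We may assume that $\gamma_R(e)=e$, and we have $\|\gamma_R-L\|\ge\eta$ for all $L\in\mathcal L(C_0)$.

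The maps $\gamma_R$ are $C_0$-Lipschitz on $B(e,R/4)$. Along a sequence $R\to\infty$ they converge locally uniformly to a $C_0$-Lipschitz map of $\H^n$ that fixes $e$ and has complex linear differential. By Theorem~\ref{liouville}(a) the limit belongs to $\mathcal L(C_0)$, which is a contradiction.
\end{proof}

\begin{proposition}\label{small}
For every $p_0\in(n+1,2n+2)$ there is $K_0>1$ such that every positive weakly $K_0$-quasiregular map in $W^{1,p_0}_\loc(U,\H^n)$ is quasiregular.
\end{proposition}

\begin{proof}
Let $\eta\in(0,1)$, to be chosen later, and take $R$ and $K_0$ from Lemma~\ref{flat}. Let $f\in W^{1,p}_\loc$, $p_0\le p<\nu$, be positive and weakly $K_0$-quasiregular. We verify \eqref{local} for a ball $B$ of radius $r$ with $10B\Subset U$. Put
$$m=\bigl(M(D^q1_{10B})\bigr)^{1/q},\qquad b=r^{-1}M\bigl((u-a)1_{10B}\bigr),\qquad t_0=C\Bigl(\fint_{10B}D^q\Bigr)^{1/q}.$$
We may assume that $t_0>0$. By the weak type estimate for $M$, we can choose $C$ so that the closed set $G_t=\{m\le t\}$ meets $B$ for all $t>t_0$. We claim that for these $t$,
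\begin{equation}\label{truncated}
\int_{B\cap G_t}J\le C\eta\,t^\nu\,|2B\setminus G_t|+C\int_{2B}b\,\min(m,t)^{\nu-1}.
\end{equation}

To prove the claim, we mollify $f$ at a scale proportional to the distance from $G_t$. Let $0<\epsilon<r$ and $\rho=\dist(\cdot,G_t)+\epsilon$. A Whitney partition of unity provides a smooth function $\tilde\rho$ with
$$\rho\le\tilde\rho\le2\rho,\qquad|\nabla_h\tilde\rho|\le C,\qquad|T\tilde\rho|\le C/\rho.$$
For $x\in2B$, the ball $B(x,\tilde\rho(x))$ lies in $10B$ and meets $G_t$. Fix an even smooth probability density $k_0$ supported in $B(e,1)$. For a map $g$ write $\hat g(y,s)=\int g(y\,\delta_sy')k_0(y')\,dy'$, and note that $\hat g(y,s)=g(y)$ if $g$ is affine. On $2B$ define
$$\sigma=\tilde\rho/R,\qquad\tilde f(x)=\hat f(x,\sigma(x)).$$
The map $\tilde f$ is smooth. Let $\tilde J$ be its Euclidean Jacobian, and let $\tilde u=x_1\circ\tilde f$. Then $|\tilde u-a|\le Crb$.

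Fix $x\in2B$ and write $\sigma=\sigma(x)$. For $\tau>0$ and $c\in\H^n$ consider
$$g(y)=\delta_{1/(\tau\sigma)}\bigl(c^{-1}f(x\delta_\sigma y)\bigr),$$
and define $\tilde g$ from $\tilde f$ in the same way. Then $\tilde g(y)=\hat g(y,s(y))$, where $s(e)=1$ and the Euclidean gradient of $s$ at $e$ is bounded by $C$. Hence, for every affine map $L$, the $1$-jet of $\tilde g-L$ at $e$ is bounded by $C\|g-L\|$. Moreover, $\tilde J(x)=\tau^\nu\det D\tilde g(e)$. We make three choices of $\tau$ and $c$.
\begin{itemize}
\item[(i)] If $\tau=t$, then Lemma~\ref{flat} applies to $g$. For a suitable $c$ we have $\|g-L\|<\eta$ with $L\in\mathcal L(C_0)$. So $\|g\|\le C$, and since $\det L\ge0$, we get $\tilde J(x)\ge-C\eta t^\nu$.
\item[(ii)] If $\tau=m(x)<\infty$, then (S2) gives $\|g\|\le C$ for a suitable $c$.
\item[(iii)] If $x\in G_t$, then $\sigma\to0$ as $\epsilon\to0$. Taking $\tau=1$ and $c=f(x)$, we see from (S1) that $\tilde J(x)\to J(x)$ for almost every $x\in G_t\cap2B$.
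\end{itemize}

Let $\phi\in C_c^\infty(2B)$ satisfy $1_B\le\phi\le1$, $|\nabla_h\phi|\le C/r$ and $|T\phi|\le C/r^2$. Since $\sigma\le4r$, the gradient of $y\mapsto\phi(x\delta_\sigma y)$ at $e$ is at most $C\sigma/r$. The form $\omega$ is left invariant and has weight $\nu-1$. So (i) and (ii) give
$$|d\phi\wedge\tilde f^*\omega|\le Cr^{-1}\min(m,t)^{\nu-1}.$$
As $\tilde f^*\vol=d((\tilde u-a)\tilde f^*\omega)$, Stokes' theorem yields
$$\int\phi\tilde J\le C\int_{2B}b\,\min(m,t)^{\nu-1}.$$
By (i), the functions $\phi\,(\tilde J+C\eta t^\nu)$ are nonnegative. Letting $\epsilon\to0$, we obtain \eqref{truncated} from (iii) and Fatou's lemma.

Next we multiply \eqref{truncated} by $(\nu-p)t^{p-\nu-1}$ and integrate over $t>t_0$. With $\mu=\max(m,t_0)$, and using $D^\nu\le2J$, we find
$$\int_BD^\nu\mu^{p-\nu}\le C\int_{2B}(\eta\mu^p+b\mu^{p-1})\le C\int_{2B}(\eta\mu^p+\eta^{-\nu}b^p).$$
For $0<\kappa<1$ we have $D^p\le\kappa\mu^p+\kappa^{-\nu}D^\nu\mu^{p-\nu}$, as one sees by distinguishing whether or not $D\le\kappa\mu$. Take $\eta=\kappa^{\nu+1}$. Since $p\ge p_0>q$, the maximal theorem gives
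$$\int_BD^p\le C_2\,\kappa\int_{10B}D^p+C(n,\kappa)\,r^{-p}\int_{10B}|u-a|^p,$$
where $C_2$ depends only on $n$ and $p_0$. We choose $\kappa$ with $C_2\kappa\le\theta_0$. This fixes $\eta$ and $K_0$, and Lemma~\ref{criterion} completes the proof.
\end{proof}

\section{Weakly quasiregular maps with a pole}

The lower bounds in Theorem~\ref{critical} come from a variant, with negative exponent, of the radial stretch map of Balogh, F\"assler and Platis~\cite{BFP}.

\begin{lemma}\label{example}
For $0<\kappa\le1$ there is a positive weakly quasiregular map $g_\kappa$ of $\H^n$ that belongs to $W^{1,p}_\loc$ if and only if $p<\nu/(1+\kappa)$. The map $g_1$ is the inversion.
\end{lemma}

\begin{proof}
Off the vertical axis, write $t+i|z|^2=e^{\xi+i\vartheta}$ with $0<\vartheta<\pi$, and $z=|z|e^{i\vartheta/2}\zeta$ with $|\zeta|=1$. Let $\alpha$ be the form $\sum(x_jdy_j-y_jdx_j)$ in the variable $\zeta$. Then
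$$\theta=e^\xi\sin\vartheta\,(\cot\vartheta\,d\xi+2\alpha).$$
Define $g_\kappa(\xi,\vartheta,\zeta)=(-\kappa\xi,\tilde\vartheta,\zeta)$, where
$$e^{i\tilde\vartheta}=\frac{-\cos\vartheta+i\kappa\sin\vartheta}{N},\qquad N=(\cos^2\vartheta+\kappa^2\sin^2\vartheta)^{1/2}.$$
Since $\cot\tilde\vartheta=-\kappa^{-1}\cot\vartheta$, we get $g_\kappa^*\theta=\lambda\theta$ with $\lambda=\kappa N^{-1}e^{-(1+\kappa)\xi}>0$. In the original coordinates,
$$g_\kappa(z,t)=\bigl(\lambda^{1/2}e^{i(\tilde\vartheta-\vartheta)/2}z,\ e^{-\kappa\xi}\cos\tilde\vartheta\bigr).$$
This formula shows that $g_\kappa$ is smooth on $\H^n\setminus\{e\}$ and that $g_1$ is the inversion.

We have $g_\kappa\circ\delta_r=\delta_{r^{-\kappa}}\circ g_\kappa$. So $|D_hg_\kappa|^\nu/\lambda^{n+1}$ is continuous and dilation invariant, hence bounded. For the same reason, $d(g_\kappa(x),e)$ is comparable to $d(x,e)^{-\kappa}$, and $|D_hg_\kappa(x)|$ is comparable to $d(x,e)^{-1-\kappa}$. Cutting off at distance $r$ from $e$ produces an error $O(r^{\nu-1-\kappa})$ in the definition of the weak derivatives. Thus the singular point does not contribute to them, and the lemma follows.
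\end{proof}

\begin{proof}[Proof of Theorem~\ref{critical}]
Theorem~\ref{carnot} gives $p_n(K)<2n+2$. The function $p_n$ is nondecreasing, so Lemma~\ref{example} shows that $p_n(K)\ge n+1$ for all $K$, and that $p_n(K)\to2n+2$ as $K\to\infty$. By Proposition~\ref{small}, $p_n(K)\to n+1$ as $K\to1$.

Finally, let $f\in W^{1,n+1}_\loc$ be weakly $1$-quasiregular on a domain. If $f$ is positive, it is constant or M\"obius by Theorem~\ref{liouville}(a). By \eqref{pole} there is no pole in the domain, so $f$ is smooth. For even $n$ positivity is automatic. For odd $n\ge3$, Theorem~\ref{liouville}(b) shows that the same argument applies to $f$ or to its conjugate.
\end{proof}

We close with two points that our arguments leave open. The first is the exact value of $p_n(K)$ for $1<K<\infty$. The second concerns odd $n$ and maps for which $\lambda$ changes sign. Theorem~\ref{carnot} covers such maps, but Proposition~\ref{small} does not, and Theorem~\ref{liouville}(b) needs $n\ge3$. In particular, we do not know whether $\lambda$ can change sign for a weakly $1$-quasiregular map of $\H^1$ of class $W^{1,2}_\loc$.

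\end{document}
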